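# The twisted Gan–Gross–Prasad conjectures for U(V) ⊂ GL(V)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local, global and refined global conjectures of Gan, Gross and Prasad for the pair U(V) ⊂ GL(V) with the Weil representation. The local theorem holds over every local field of characteristic zero. The global theorem holds for every cuspidal representation and every quadratic extension of number fields.

## 1. Results

Let $E/F$ be a quadratic extension, with conjugation $\sigma:x\mapsto\bar x$ and quadratic character $\eta$. Fix a nontrivial additive character $\psi$ and a character $\mu$ of $E^\times$ extending $\eta$ (globally, characters of $\mathbb A/F$ and $\mathbb A_E^\times/E^\times$). For an $n$-dimensional skew-Hermitian space $V$, let $\omega_V$ be the Weil representation of $H=\mathrm U(V)\subset \mathrm{GL}(V)\cong \mathrm{GL}_n(E)$. Write $\nu_\pi$ for the central character of $\pi$.

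**Theorem A.** Let $F$ be a local field of characteristic zero and $\pi$ an irreducible admissible representation of $\mathrm{GL}_n(E)$.

1. $\sum_V\dim\mathrm{Hom}_{\mathrm U(V)}(\pi,\omega_V)\le1$.
2. If $\pi$ is generic, the sum is $1$, and the contributing space satisfies
$$\mu(\det V)=e(\pi):=\epsilon(\tfrac12,\pi\times{}^\sigma\pi^\vee\times\mu^{-1},\psi_E)\,\nu_\pi(-1)^n\,\eta(-1)^{n(n-1)/2}.$$

Now let $F$ be a number field and $\pi$ a cuspidal representation of $\mathrm{GL}_n(\mathbb A_E)$, which we may take to be unitary. Let $L(s)=L(s,\pi\times{}^\sigma\pi^\vee\times\mu^{-1})$ be the completed $L$-function. Using the Tamagawa measure $dh=\prod dh_v$, put
$$P_V(\varphi,\phi)=\int_{[H]}\varphi(h)\,\overline{\theta_\phi(h)}\,dh\qquad(\varphi\in\pi,\ \phi\in\omega_V).$$

**Theorem B.** $P_V\ne0$ if and only if $L(\frac12)\neq0$ and $\mathrm{Hom}_{H_v}(\pi_v,\omega_{V_v})\ne0$ for all $v$. If $L(\frac12)\neq0$, exactly one $V$ has $P_V\neq0$.

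For tempered $\pi_v$, put $\mathcal I_v(\varphi,\phi)=\int_{H_v}\langle\pi_v(h)\varphi,\varphi\rangle\overline{\langle\omega(h)\phi,\phi\rangle}\,dh_v$. The local inner products factor the $L^2$ product on $\omega_V$ and the Petersson product of total volume one. Put
$$\mathcal L=\frac{L(\frac12)}{\prod_{k=1}^nL(k,\eta^k)}\cdot\frac{\prod_{k=0}^{n-1}\zeta_E(s+k)}{L(s,\pi\times\pi^\vee)}\bigg|_{s=1},$$
and let $\mathcal L_v$ be its local factor.

**Theorem C.** If $\pi$ is everywhere tempered, then for factorizable vectors
$$|P_V(\varphi,\phi)|^2=\mathcal L\prod_v\mathcal L_v^{-1}\mathcal I_v(\varphi_v,\phi_v),$$
and almost all factors equal $1$.

These are the local, global and refined global conjectures of [GGP, §2]. We do not treat the biquadratic variant $\mathrm U(V)\subset \mathrm U(V_K)$.

**Previous results.**

- [GGP] proves the local conjecture for $n\le2$, for $p$-adic unitary principal series and for the Steinberg representation. It proves the refined conjecture for $n=1$.
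- Le [Le1] proves A(2) for tempered representations over $p$-adic fields. This requires $p$ odd; see [Le2, §1].
- Wang [W] proves the global nonvanishing criterion under local hypotheses: $E/F$ is everywhere unramified and split at archimedean and dyadic places, all data are unramified at inert places, and $\pi$ is supercuspidal at two split places. Her refined formula also assumes an unramified computation.
- Lu, Wang and Zhang [LWZ] treat general $K$ under similar hypotheses, for tempered representations.

**Method.** We use Wang's relative trace formulas and the normal representatives of [W, LWZ]. Our proofs are independent of [Le1, Le2]. Instead of proving smooth transfer for all test functions, we show three things. Matching does not depend on the representative (Lemma 3). Every nonzero relative character is nonzero where transfer is available (Lemma 1 and Proposition 2). Spectral multipliers preserve matching (Proposition 9).

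## 2. Preliminaries

In §§2–4, $F$ is local and $E$ is a quadratic étale algebra. Over archimedean fields, representations are Casselman–Wallach, functionals are continuous, and tensor products are completed. We view $\mathrm{Hom}_H(\pi,\omega)$ as the space of invariant sesquilinear pairings. Put
$$G=\mathrm{GL}_n(E),\qquad G_0=\mathrm{GL}_n(F),\qquad \chi(g)=\mu(\det g)|\det g|_E^{1/2}.$$

### Weil representations

Fix $j\in E^\times$ with $\bar j=-j$. The skew-Hermitian form $(\,,)$, linear in the first variable, gives a Hermitian form $\langle\,,\rangle=(2j)^{-1}(\,,)$ and a symplectic form $[\,,]=\mathrm{Tr}(\,,)$. Let $\mathfrak s_V$ be the space of self-adjoint operators.

The Heisenberg operators on $\omega=\omega_V$ satisfy $\rho(v)\rho(v')=\psi(\frac12[v,v'])\rho(v+v')$. Sending $\bar\phi_1\otimes\phi_2$ to $\Phi(v)=\langle\rho(v)\phi_2,\phi_1\rangle$ identifies $\bar\omega\otimes\omega$ with $\mathcal S(V)$. Write $\Omega$ for the resulting action of $H\times H$. Then $\Omega(h,h)\Phi(v)=\Phi(h^{-1}v)$.

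There is a constant $\kappa_V\ne0$ such that, for $b\in\mathfrak s_V$ with $z=b+j$ invertible and $u=z/z^*$,
$$(\Omega(u^{-1},1)\Phi)(0)=\kappa_V\,\chi(z)\int_V\Phi(v)\psi(\langle bv,v\rangle)\,dv.\tag{1}$$
Indeed, $\mathcal S(V)$ is the Schrödinger model of $\mathrm U(V^-\oplus V)$ for the diagonal Lagrangian. We have $(1,u)=p\cdot(1,-1)\cdot p'$, where $p'$ lies in the Siegel unipotent radical and $p$ acts on the diagonal by $z/j$. Kudla's formulas [K] give (1).

Two splittings differ by a character, so (1) determines $\omega$ even without the value of $\kappa_V$. This has two consequences.

- If $V$ comes by trace from a line over $K=E\otimes k$, then $\omega|_{K^1}$ is the Weil representation of that line for $\psi\circ\mathrm{Tr}$ and $\mu\circ\mathrm N$.
- In an orthogonal basis there is an antiunitary operator $C$ with $C\rho(v)C^{-1}=\rho(\bar v)$ and $C\omega(h)C^{-1}=\omega(\bar h)$.

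Let $F^n$ denote columns and $F_n$ rows. On $\mathcal S(E^n)$ put
$$R(g)\Phi(e)=\chi(g)^{-1}\Phi(g^{-1}e),\qquad \Phi^\dagger(x,y)=\int_{F^n}\Phi(w+jx)\psi(-yw)\,dw .$$
For $h\in G_0$ we have $(R(h)\Phi)^\dagger(x,y)=\eta(\det h)\Phi^\dagger(h^{-1}x,yh)$.

### Test functions

Put $\mathcal S=\bigoplus_V\mathcal S(\mathrm{GL}(V)\times V)$ and $\mathcal S'=\mathcal S(G\times E^n)$, with actions
$$((h_1,h_2)f)(g)=\Omega(h_1,h_2)f(h_1^{-1}gh_2),\qquad (gf')(\gamma)=R(g)f'(g^{-1}\gamma\bar g).$$
The *norm* of an element is $A=g^*g$ on the first side and $A=\gamma\bar\gamma$ on the second. Its characteristic polynomial $a(g)$ or $a(\gamma)$ lies in $F[t]$.

Supports always refer to the group variable. A functional $\xi$ *factors through* $\pi$ if $\xi(\alpha\otimes\Phi)=0$ whenever $\pi(\alpha)=0$.

If $E=F\times F$, write $V=F^n\times F_n$ and let $(\gamma_1,\gamma_2)$ act by $(x,y)\mapsto(\gamma_1x,y\gamma_2)$. This identifies $G$ with $\mathrm{GL}(V)$, with a transpose in the second factor. The function attached to $\bar\phi_1\otimes\phi_2$ is then $(\bar\phi_1\otimes\phi_2)^\dagger$. We obtain an isomorphism $\mathcal S'\cong\mathcal S$, equivariant for $G=H\times H$, and we identify the two spaces at split places.

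### Charts

For monic $a\in F[t]$ of degree $n$ with $a(0)\neq0$, put $F_a=F[t]/(a)$ and $E_a=E[t]/(a)$. Call $a$ *normal* if $t=\zeta\bar\zeta$ for some $\zeta\in E_a$. If $\gamma\bar\gamma$ has a cyclic vector $e$, then $a(\gamma)$ is normal: write $\gamma\bar e=\zeta e$.

A *chart* is a pair $(p,a_0)$, with $p\in E[t]$ and $a_0\in F[t]$ monic of degree $n$, such that $q=p\bar p$ is injective on the roots of $a_0$ and $qq'$ does not vanish there. Then $q$ maps a small neighbourhood $\mathcal U$ of $a_0$ isomorphically onto an open set $\mathcal U'$ of polynomials. A matrix $X$ with characteristic polynomial in $\mathcal U$ is a polynomial in $q(X)$, with coefficients analytic on $\mathcal U'$. Hence we have isomorphisms
$$\begin{aligned}H\times\mathfrak s_V(\mathcal U)&\cong\{g:a(g)\in\mathcal U'\},&(h,X)&\mapsto h^{-1}p(X),\\ G\times^{G_0}\mathfrak{gl}_n(\mathcal U)&\cong\{\gamma:a(\gamma)\in\mathcal U'\},&(g,X)&\mapsto g^{-1}p(X)\bar g.\end{aligned}\tag{2}$$
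To invert them, solve $q(X)=A$. Then $g\,p(X)^{-1}$ is unitary, and $p(X)^{-1}\gamma\sigma$ is a semilinear involution.

Every normal $a$ lies in a chart: by Hensel's lemma, choose $p$ with $p\bar p\equiv t \pmod{a^2}$.

### Quoted results

The groups $G_0$ and $H$ act on $\mathfrak{gl}_n\times F^n\times F_n$ and $\mathfrak s_V\times V$. Regular orbits correspond when the characteristic polynomials agree and $yX^ix=\langle X^iv,v\rangle$ for all $i$. Schwartz functions $\Psi'$ and $\Psi=(\Psi_V)$ *match* if, on corresponding orbits,
$$\eta(\det(x,Xx,\dots,X^{n-1}x))\int_{G_0}\Psi'(h^{-1}Xh,h^{-1}x,yh)\eta(\det h)\,dh=\int_H\Psi_V(h^{-1}Xh,h^{-1}v)\,dh .$$

- **(T)** On each side, the functions that have a match are dense. For $p$-adic $F$, every function has one [Z, X].
- **(FT)** If $\Psi'$ matches $(\Psi_V)$, their Fourier transforms in $X$ match after $\hat\Psi_V$ is multiplied by a constant $\epsilon_V$. This constant is a product of Weil indices and values of $\eta$. For a global $V$ it satisfies the product formula [Z, X, Ch].
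- **(FL)** In the unramified case, the standard lattice function matches the standard lattice function on the space with a self-dual lattice, and $0$ on the other space [Y, BP1].
- **(D)** For $p$-adic $F$, every $H$-invariant distribution on $\mathfrak s_V\times V$ is invariant under $(X,v)\mapsto(\bar X,-\bar v)$ [AGRS].
- **(R1)** Theorem A holds for $n=1$ (Moen, Rogawski; see [GGP, §3.1]). In particular, the Weil representations of two non-isomorphic lines are disjoint.
- **(M)** Let $\pi$ be cuspidal and fix a level. There is a multiplier $\mathsf m$ of the adelic Schwartz algebra such that $\pi(\mathsf m\alpha)=\pi(\alpha)$ and $\mathsf m\alpha$ maps $L^2([G],\nu_\pi)$ into $\pi$. It is built from archimedean multipliers and from spherical Hecke operators away from any given finite set. The archimedean multipliers act by functions of the infinitesimal character. They form a module over the invariant polynomials, and include rapidly decreasing functions that are nonzero at any given point [BLZZ, §§1–3].

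We also use standard Rankin–Selberg theory [JPSS, J].

## 3. Supports and multiplicity one

In this section $E$ is a field. Stratify the group by the Jordan type of the norm over $\bar F$, forgetting the eigenvalues. Over $\bar F$ the norm becomes the smooth map $(\gamma_1,\gamma_2)\mapsto\gamma_2\gamma_1$, so the strata are smooth. Identify covectors with matrices by left translation and the trace form.

**Lemma 1.** Let $\xi\ne0$ factor through an irreducible $\pi$. Let $\Sigma$ be a stratum of maximal dimension meeting its support. Then the norms of the elements of $\Sigma$ are cyclic.

*Proof.* Near a point $g_0\in\Sigma\cap\operatorname{supp}\xi$, the support lies in $\Sigma$. We show that, for suitable such $g_0$, every conormal vector to $\Sigma$ is nilpotent.

Suppose $F=\mathbb R$. A distribution $\xi(\cdot\otimes\Phi)$ is an eigendistribution of the centre of the enveloping algebra. Its term of highest transversal order along $\Sigma$ forces the symbols of positive degree to vanish on the conormal space. This is nilpotence.

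Suppose $F$ is $p$-adic, and put $K_m=1+\varpi^mM_n(\mathcal O_E)$. By taking nested balls, choose $g_0$ and $\Phi$ such that $\xi(1_{g_0K_m}\otimes\Phi)\neq0$ for all large $m$. Choose $s_m\in F$ with $|s_m|^2\asymp|\varpi|^{-3m/2}$. For a covector $Y$, define $\alpha_m$ on $g_0K_m$ by $\alpha_m(g_0(1+X))=\psi(s_m^2Y(X))$. We use an observation going back to Howe and Harish-Chandra (compare [AGS]):

$(*)$ *If $\pi(\alpha_m)\neq0$ for all large $m$, then $Y$ is nilpotent.*

Indeed, fix $m_0$ with $\pi^{K_{m_0}}\ne0$. By irreducibility, a character of $K_m$ occurring in $\pi$ is trivial on some $K_m\cap gK_{m_0}g^{-1}$. Dualizing lattices, $Y$ is within $O(|\varpi|^{m/2})$ of a matrix whose eigenvalues tend to $0$. This proves $(*)$.

If $Y$ is conormal, then $\alpha_m=1$ on $\Sigma\cap g_0K_m$ for large $m$. So $(*)$ applies.

Finally, over $\bar F$ the conormal space consists of the matrices commuting with $A$ and having trace zero on each generalized eigenspace. If some eigenvalue had two Jordan blocks, this space would contain a non-nilpotent element. ∎

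**Proposition 2.** Let $F$ be $p$-adic and let $V_1,V_2$ be two forms on $E^n$. Let $\xi\neq0$ be an $H_1\times H_2$-invariant functional on $\mathcal S(G)\otimes\bar\omega_1\otimes\omega_2$ that factors through $\pi$. Then its support contains an element $g:V_2\to V_1$ with $a(g)$ normal.

*Proof.* Take $g_0$ and $\Phi$ as above, and suppose $a(g_0)$ is not normal. It then has an exact primary factor $P^d$ such that, with $k=F[t]/(P)$, the algebra $K=E\otimes k$ is a field and $t\notin \mathrm NK^\times$. For $g\in\Sigma$ near $g_0$, the factor $P$ varies analytically and keeps these properties.

*Step 1: functionals invariant under the stabilizer.* The $P$-primary part $W\subset V_2$ is free of rank one over $K[\varepsilon]/(\varepsilon^d)$. Pulled back by $g$, the form of $V_1$ is $\langle t\,\cdot,\cdot\rangle$. The stabilizer $T$ of $g$ is the norm-one group of $E[A]$. Let $\lambda$ be a $T$-invariant functional on $\bar\omega_1\otimes\omega_2$.

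We claim that $\lambda$ is invariant under $\rho(\varepsilon^{d-i}W)$, in each factor, for $i\le d/2$. Assume this for some $i$ with $d-2i\ge2$. Then $\lambda$ descends to the Weil representations of $\varepsilon^iW/\varepsilon^{d-i}W$. In the mixed model for the last line of this subquotient, $\exp(jb\varepsilon^{d-2i-1})$, for $b\in k$, acts by multiplication by
$$\psi\bigl(\mathrm{Tr}_{k/F}\,bc\,(x_2\bar x_2-t\,x_1\bar x_1)\bigr),\qquad x_1,x_2\in K,$$
for some $c\in k^\times$. This quadratic form is anisotropic. Hence $\lambda$ is supported at $x_1=x_2=0$, which is the claim for $i+1$.

If $d$ is odd, we end with two non-isomorphic lines over $K$, and (R1) gives $\lambda=0$. The orbits in $\Sigma$ are closed there and have abelian stabilizers. Bernstein's localization principle and Frobenius descent [Be] then give $\xi=0$ near $g_0$, a contradiction.

So $d=2r$. Put $L(g)=\varepsilon^rW$. By the same principle, $\xi(f)$ is unchanged when $f(g)$ is replaced by $\rho(l(g))f(g)$. Here $l(g)\in L(g)$ is any analytic section and $\rho$ acts on $\omega_2$.

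*Step 2: more covectors must be nilpotent.* Given $v\in L(g_0)$, choose $l$ with $l(g_0)=v$. Let $Y$ be a covector whose restriction to $\Sigma$ is $-\frac12d[v,l]$. For large $m$ and $g\in\Sigma\cap g_0K_m$, the vector $s_m(v-l(g))$ is small enough to fix $\Phi$. Therefore
$$\alpha_m(g)\,\rho(-s_ml(g))\,\rho(s_mv)\Phi=\Phi .$$
It follows that $\xi(\alpha_m\otimes\rho(s_mv)\Phi)\neq0$, so $Y$ is nilpotent by $(*)$. The pairs $(v,Y)$ form a vector space, so this remains true over $\bar F$.

*Step 3: one of them is not.* Over $\bar F$ write $v=(x,y)$, and take a Jordan block of $A$ belonging to $P$. Let $Y_0$ be $1$ on its first $r$ basis vectors, $-1$ on its last $r$, and $0$ on the other blocks. Then $AY_0A^{-1}-Y_0$ has rank one and equals $2j\,xy$ for some $(x,y)\in L(g_0)\otimes\bar F$.

Put $Y=\mathrm{tr}(Y_0A^{-1}dA)$. On $dA=[Z,A]$, both $Y$ and $-\frac12d[v,l]$ equal $2j\,yZx$. Both vanish when $A$ is rescaled on a generalized eigenspace. So $Y$ is one of the covectors of Step 2, but it is not nilpotent. ∎

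### Proof of A(1) for $p$-adic $F$

Let $\ell_i\neq0$ be invariant pairings for $V_i$, $i=1,2$. Use diagonal Gram matrices, equal if $V_1\cong V_2$. Put $g^\top=\overline{g^*}$, with the adjoint taken in $V_2$.

By Gelfand–Kazhdan, $\pi$ has a nondegenerate bilinear form $B$, symmetric up to sign, with $B(\pi(g)e,e')=B(e,\pi(g^\top)e')$. Through $B$, regard $\ell_i(\cdot,\phi)$ as a generalized vector $\ell_i(\phi)$. Then
$$\xi_{12}(\alpha\otimes\bar\phi_1\otimes\phi_2)=B\bigl(\ell_1(\phi_1),\pi(\alpha)\ell_2(C\phi_2)\bigr)$$
satisfies the hypotheses of Proposition 2. So some $g$ has $a(g)$ normal. Then $g\,\zeta(A)^{-1}$ is an isometry, and $V_1=V_2$.

Put $f^\top(g,v)=f(g^\top,-\bar v)$. This sends $\bar\phi_1\otimes\phi_2$ to $\overline{C\phi_2}\otimes C\phi_1$, so $\xi_{12}^\top=\pm\xi_{21}$. In a chart (2), an invariant functional is determined by its restriction to the transversal $\{p(X)\}$. This restriction is an $H$-invariant distribution on $\mathfrak s_V(\mathcal U)\times V$, on which $\top$ acts by $(X,v)\mapsto(\bar X,-\bar v)$.

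By (D), $\xi_{12}-\xi_{12}^\top$ vanishes on every chart. By Proposition 2 it is zero. Hence $\ell_1\otimes\ell_2=\pm\ell_2\otimes\ell_1$, and the $\ell_i$ are proportional. ∎

### Proof of A(1) for $F=\mathbb R$

The representation $\pi$ is a quotient of a principal series $\chi_1\times\dots\times\chi_n$ with $|\chi_i|=|\cdot|^{s_i}$ and $s_1\ge\dots\ge s_n$. We apply Bruhat theory to the finitely many $H$-orbits of flags.

Every flag has an adapted basis and an involution $w$ such that $\langle e_i,e_k\rangle\neq0$ exactly when $k=w(i)$. Let $B$ be the stabilizer of the flag. A contribution of its orbit requires an $H\cap B$-invariant functional on
$$(\textstyle\bigotimes\chi_i)\,\delta_B^{1/2}\delta_{H\cap B}^{-1}\otimes\mathrm{Sym}^m(\mathfrak n\cap\mathfrak s_V)\otimes\bar\omega$$
for some $m\ge0$.

Suppose $w\ne1$, and take $d=\mathrm{diag}(2^{w(i)-i})\in H\cap B$. We examine each factor.

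- The first factor has modulus at least $1$ at $d$, by the ordering of the $s_i$.
- The modulus characters cancel, because the non-inversions $(i,k)$ and $(w(i),w(k))$ have opposite weights.
- The weights on $\mathfrak n\cap\mathfrak s_V$ come from inversions, and exceed $1$.
- Use the mixed model of $\omega$ for the span of the $e_i$ with $i<w(i)$. The transvections along these $e_i$ lie in $H\cap B$. They act unipotently on the finite-dimensional factor, and by $\psi(b|x_i|^2)$ on $\omega$. So the functional factors through a finite jet at $x=0$, where the eigenvalues of $d$ have modulus greater than $1$.

Thus no such functional exists.

The orbits with $w=1$ are open. As $V$ varies, they correspond to sequences of lines $(V_1,\dots,V_n)$, and each contributes at most $\prod\dim\mathrm{Hom}(\chi_i,\omega_{V_i})$. By (R1) the total is $1$. ∎

## 4. Matching

A *triple* $(a,\zeta,c)$ consists of a separable polynomial $a$, an element $\zeta\in E_a^\times$ with $\zeta\bar\zeta=t$, and $c\in F_a^\times$. Identify $F^n$ with $F_a$ by the basis $t^i$, and $F_n$ with $F_a$ by the trace. Let $V_c$ be $E_a$ with the Hermitian form $\mathrm{Tr}_{E_a/E}(cu\bar v)$. Put
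$$O(\zeta,c)=\int_{H\times H}((h_1,h_2)f_{V_c})(\zeta,1)\,dh_1dh_2,\qquad O'(\zeta,c)=\int_G(gf')^\dagger(\zeta,1,c)\,dg.$$

The orbit of $\zeta$ is closed. Its stabilizer, $T=E_a^1$ or $F_a^\times$, acts freely on the indicated vector with closed orbit. Since $\Omega$ and $R$ have moderate growth, the integrals converge absolutely and are continuous in the triple.

We say that $f$ and $f'$ *match* if $O=O'$ for all triples. The same definition applies over a finite product of local fields. Simultaneous translation by the centre preserves matching. At split places each function matches itself, once we rescale the identification by the ratio of the Haar measures.

**Lemma 3.** Fix $a$. If $O(\zeta,\cdot)=O'(\zeta,\cdot)$ for one $\zeta$, the same holds for every $\zeta$.

*Proof.* Let $b\in F_a$, with $z=b+j$ invertible. Fourier inversion and the substitution $g\mapsto zg$ give
$$\int_{F_a}O'(\zeta,c)\psi(\mathrm{Tr}\,bc)\,dc=\chi(z)^{-1}Q'(\zeta\bar z/z),\qquad Q'(\zeta)=\int_G(gf')(\zeta,1)\,dg.$$

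On the other side, write $c=c_0v\bar v$, with $c_0$ running over $F_a^\times/\mathrm NE_a^\times$. Lebesgue measure on $V_{c_0}$ is a constant multiple of $dc$ times Haar measure on $T$. So (1) gives
$$\int_{F_a}O(\zeta,c)\psi(\mathrm{Tr}\,bc)\,dc=\chi(z)^{-1}Q(\zeta\bar z/z),\qquad Q(\zeta)=\sum_{c_0}C_{c_0}\int_{T\backslash H\times H}((h_1,h_2)f_{V_{c_0}})(\zeta,0).$$
The constants $C_{c_0}$ do not depend on $\zeta$. All the integrals converge absolutely, and $Q,Q'$ are continuous.

The elements $\bar z/z$ are dense in $T$. Hence the hypothesis is equivalent to $Q=Q'$ on the whole set $\{\zeta:\zeta\bar\zeta=t\}$. ∎

The next lemma is Wang's fundamental lemma [W], now for all representatives.

**Lemma 4.** Suppose the data are unramified, $2j$ is a unit, and the standard compact subgroups have volume one. Let $f^0=1_{\mathrm{GL}(\Lambda)\times\Lambda}$ on the space with a self-dual lattice $\Lambda$, and $0$ on the other space. Then $f^0$ matches $f'^0=1_{G(\mathcal O)\times\mathcal O_E^n}$.

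*Proof.* Both sides vanish unless $a$ is integral with unit constant term. In that case Lemma 3 lets us take $\zeta=p(t)$ with $p$ integral. Let $X$ be multiplication by $t$.

If $h^{-1}p(X)$ preserves a self-dual lattice, so does $X=p(X)^*p(X)$. Hence so do $p(X)^{\pm1}$ and $h$. Likewise, a lattice stable under $p(X)\sigma$ is stable under its square $X$, and hence under $\sigma$. The two orbital integrals therefore reduce to those in (FL). ∎

Fix a chart and a cutoff $\beta\in C_c^\infty(\mathcal U)$. Define the *descents*
$$\Psi_V(X,v)=\beta(X)\int_H((h,1)f)(p(X),v)\,dh,\qquad \Psi'(X,x,y)=\beta(X)\int_{G_0\backslash G}(gf')^\dagger(p(X),x,y)\,dg.$$
The second integral uses a measurable section of polynomial growth. Both are Schwartz functions, because the isomorphisms (2) are semialgebraic. Their orbital integrals are $\beta O$ and $\pm\beta O'$. The sign comes from the change of basis from $X^i$ to $q(X)^i$, and is constant when $\mathcal U$ is small.

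**Lemma 5.** Suppose the support of a functional on $\mathcal S$ or $\mathcal S'$ contains an element with normal polynomial. Then the functional is nonzero on a member of a matching pair.

*Proof.* Take a chart containing this element. Choose a compactly supported smooth function $b$ of integral one on $H$. Choose another, $b'$, on a local section of $G_0\backslash G$. Using (2), lift any $\Psi$ and $\Psi'$ by
$$((h,1)f)(p(X))=b(h)\beta(X)\Psi(X),\qquad (gf')^\dagger(p(X))=b'(g)\beta(X)\Psi'(X),$$
and extend by zero. The lifts are continuous. By Lemma 3 they take matching pairs to matching pairs, up to the constant sign.

As $b$ or $b'$ varies, the lifts span a dense subspace of the functions supported near the given element. Now apply (T). ∎

Let $F$ be $p$-adic and $E$ split. Call $f'$ *good* if it satisfies the following conditions.

- On its support, $a(\gamma)$ has $n$ distinct roots in $F$.
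- $f'(\gamma)$ vanishes on every proper $\gamma\sigma$-stable submodule of $E^n$.
- $f'(\gamma)$ has integral zero on every coset of every nonzero such submodule.

**Lemma 6.** A function satisfying the first condition has the same image in the $G$-coinvariants as a good function.

*Proof.* The stable submodules are the sums of the eigenspaces $M_i$ of $\gamma\bar\gamma$. We can order these locally in $a$. Let $t_i(\gamma)$ act by $\varpi$ on $M_i$ and trivially on the other eigenspaces. It stabilizes $\gamma$. By localization, the operator $f'(\gamma)\mapsto R(t_i(\gamma))f'(\gamma)$ is the identity on coinvariants.

This operator multiplies the restriction to $\bigoplus_{k\ne i}M_k$ by $|\varpi|^{-1}$, and the integrals along $M_i$ by $|\varpi|$. So apply $\prod_i(t_i-|\varpi|)(t_i-|\varpi|^{-1})$ and divide by its value at $t_i=1$. ∎

This is a fibrewise version of the Kudla–Rallis regularization.

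## 5. Comparison of trace formulas

Now $F$ is a number field. Global test functions equal $f^0$ or $f'^0$ outside a finite set. A pair $(f,f')$ is *good* if both members have the same good tensor factor at some split finite place $v_0$.

Let $\Theta$ denote summation over rational vectors. By Poisson summation, $\Theta(\Phi)=\Theta(\Phi^\dagger)$, and $\Theta(\bar\phi_1\otimes\phi_2)=\overline{\theta_{\phi_1}(1)}\,\theta_{\phi_2}(1)$. Put
$$I_a(f')=\int_{[G]}\sum_{a(\gamma)=a}\Theta((gf')(\gamma))\,dg,\qquad J_a(f)=\sum_V\int_{[H]^2}\sum_{a(\gamma)=a}\Theta(((h_1,h_2)f)(\gamma))\,dh_1dh_2 .$$
Put $I=\sum_aI_a$ and $J=\sum_aJ_a$. Write $f_z$ for the translate of $f$ by an element $z$ of the centre $Z(\mathbb A)$.

**Lemma 7.** For a good pair, $I(f'_z)$ and $J(f_z)$ converge with $|\Theta|$ in place of $\Theta$. They are continuous integrable functions on $[Z]$.

*Proof.* Take $z$ and $g$, or $z,h_1,h_2$, in Siegel sets. Let $r$ be the archimedean height of $g$ or of $(h_1,h_2)$. Let $\delta=zg^{-1}\gamma\bar g$ or $zh_1^{-1}\gamma h_2$. The contributing $\gamma^{\pm1}$ have bounded denominators, and determinants show that $\|z\|\ll\|\delta\|^C$. It suffices to bound each term by $O_m(r^{-m}\|\delta\|^{-m})$ for all $m$.

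Each term is at most $r^C$ times a Schwartz seminorm of the value $\Phi$ of the test function at $\delta$. This suffices if $\|\delta\|\ge r^\epsilon$. So assume $\|\delta\|<r^\epsilon$, with $\epsilon$ small and $r$ large.

On the linear side there is a nonzero integral vector $l$ with $|g^{-1}l|\ll r^{-c}$, or a covector with $|lg|\ll r^{-c}$. Let $M$ be the $E$-span of its iterates under $\gamma\sigma$ or its transpose. It acts on $\mathcal S(\mathbb A_E^n)$ by translations or by multiplication by characters. Write $\rho$ for this action.

On the unitary side, assume by symmetry that $h_2$ has the larger height. Take $l$ with $|h_2^{-1}l|\ll r^{-c}$, and put $L=E[\gamma^*\gamma]l$ and $M=\gamma L\oplus L$.

In both cases $M$ has a rational basis with bounded denominators which, after transport by $g$ or $(h_1,h_2)$, has size $O(r^{-c/2})$. In the unitary case the pairings of these vectors are small rational quantities with bounded denominators. So they vanish, and $M$ is isotropic.

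Insert $\rho(x)$, for $x\in M(\mathbb A)/M(F)$, just inside $\Theta$. The resulting function of $x$ has mean zero. Indeed, its mean is invariant under $M(F_{v_0})$, and so vanishes by goodness. In the unitary case we use the part of $M(F_{v_0})$ over the first place above $v_0$; it acts by translation along a nonzero stable submodule.

This function descends to a real torus of diameter $O(r^{-c/2})$ in the transported metric. Its derivatives of order $m$ are bounded by $r^C$ times a seminorm of $\Phi$, with $C$ independent of $m$. A function of mean zero on a flat torus of diameter $d$ is bounded by $O(d^m)$ times its derivatives of order $m$. This gives the required bound. ∎

**Proposition 8.** For a good matching pair, $I_a(f')=J_a(f)$ for all $a$.

*Proof.* Only separable $a$ occur. If $a$ is not normal, the sum defining $I_a$ is empty. By Hasse's norm theorem, $t$ is not a norm in some local factor $K/k$ of $E_a/F_a$. The compact subgroup $K^1$ of the adelic stabilizer has no invariants in $\Omega$, by (R1). So $J_a=0$ as well.

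Let $a$ be normal, and fix a global $\zeta$. Call a function at a split finite place $v\neq v_0$ *$\zeta$-regular* if $(gf'_v)^\dagger(\zeta,x,y)=0$ for all $g$ whenever $xy$ is not invertible. If the pair has such a factor, unfolding gives absolutely convergent sums
$$I_a(f')=\sum_{c\in F_a^\times}O'(\zeta,c),\qquad J_a(f)=\sum_{c\in F_a^\times}O(\zeta,c).\tag{3}$$
Here we use two classifications. There is one $\sigma$-conjugacy class with polynomial $a$. The elements $c$ classify the data $(V,A,\text{cyclic vector})$ with $A$ self-adjoint of polynomial $a$. The two sums in (3) agree by matching.

Choose $v\neq v_0$ completely split in $E_a$, at which the pair has a tensor factor. As functionals of that factor, $I_a$ and $J_a$ are invariant and depend only on its restriction to the orbit of $\zeta$. So they factor through the $F_{a,v}^\times$-coinvariants of $\mathcal S(E_{a,v})$. It suffices to show that these coinvariants are spanned by functions that are $\zeta\bar z/z$-regular for various $z\in E_a^\times$.

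The images of such functions include all $R(z)\Phi$ with $\Phi^\dagger$ supported where $xy$ is invertible. By weak approximation we may allow all $z\in E_{a,v}^\times$. Taking tensor products, we may assume $n=1$.

The shear $w+jx\mapsto w+bx+jx$ multiplies $\Phi^\dagger$ by $\psi(bxy)$. A functional killing all our functions is therefore invariant under these shears and their conjugates by $E_v^\times$. These generate $\mathrm{SL}_2(F_v)$, so the functional is a combination of $\Phi(0)$ and $\int\Phi$. No nonzero such combination is invariant under $R(F_v^\times)$. ∎

For cuspidal $\pi$, define $\mathcal Z(\varphi_1,\varphi_2,\Phi)$ as the continuation to $s=0$ of
$$\int_{[G]}\varphi_1(g)\overline{\varphi_2(\bar g)}\sum_{e\neq0}R(g)\Phi(e)\,|\det g|_E^{-s}\,dg.$$
This Rankin–Selberg integral represents $L(\frac12+s,\pi^\vee\times{}^\sigma\pi\times\mu)=L(\frac12+s)$. Summing over an orthonormal basis, put
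$$I_\pi(\alpha\otimes\Phi)=\sum_\varphi \mathcal Z(\pi(\alpha)\varphi,\varphi,\Phi),\qquad J_\pi(\alpha\otimes\bar\phi_1\otimes\phi_2)=\sum_\varphi P_V(\pi(\alpha)\varphi,\phi_1)\overline{P_V(\varphi,\phi_2)}.$$
We extend $J_\pi$ additively over $V$, using the measures chosen for the orbital integrals.

Suppose a good pair, acting through the group variable, maps $L^2([G],\nu)$ into cusp forms. The cuspidal kernel expansions converge in the space of functions rapidly decreasing modulo the centre. Hence
$$\int_{[Z]}I(f'_z)\nu(z)\,dz=\sum_{\nu_\pi=\nu}I_\pi(f'),\qquad\int_{[Z]}J(f_z)\nu(z)\,dz=\sum_{\nu_\pi=\nu}J_\pi(f),\tag{4}$$
with absolute convergence. On the linear side, goodness gives $\Phi(0)=\int\Phi=0$, so no continuation in $s$ is needed.

The next proof follows the global method for local identities used by Clozel, Labesse and Waldspurger.

**Proposition 9.** Let $S$ be a finite set of places, and let $f_S,f'_S$ match. Suppose that $\pi(\mathsf mf_S)=\mathsf m(\pi)\pi(f_S)$ and $\pi(\mathsf mf'_S)=\mathsf m(\pi)\pi(f'_S)$ for all irreducible unitary $\pi$, with scalars $\mathsf m(\pi)$. Then the test functions $\mathsf mf_S$ and $\mathsf mf'_S$ match.

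*Proof.* Choose a large split place $v_1\notin S$. Let $\alpha$ be a cuspidal character of $\mathrm{GL}_n$ over the residue field, inflated to $\mathrm{GL}_n(\mathcal O)$ and extended by zero. The function $\alpha\otimes\alpha\otimes1_{\mathcal O_E^n}$ kills the non-cuspidal spectrum. If $a$ is irreducible modulo $v_1$ and $\zeta,c$ are units, its orbital integral is $\alpha(t)/\alpha(1)$. By Green's character formula we can arrange that this is nonzero.

Global triples are dense in the triples over $S\cup\{v_1\}$. To see this, approximate a defining polynomial of the algebra and the coefficients of $\zeta$ and $c$, and take $\zeta\bar\zeta$ as the new generator. It therefore suffices to prove matching at a global triple $(a,\zeta,c)$ whose orbital integral at $v_1$ is nonzero.

Complete the functions to a good matching pair whose orbital integrals at this triple are nonzero at every place outside $S$. Use Lemma 6 at a place $v_0$ completely split in $E_a$, and Lemma 5 at finitely many other places. At almost all places the unit function has orbital integral $1$.

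Proposition 8 and (4) give $\sum_{\nu_\pi=\nu}(I_\pi-J_\pi)=0$. This persists when we insert spherical Hecke operators at the remaining split places, since these are invariant under transposition. Such operators separate cuspidal representations [R]. So $I_\pi(f')=J_\pi(f)$ for every $\pi$.

Multiply by $\mathsf m(\pi_S)$ and sum. By (4) and Fourier inversion on $[Z]$, we get $I(\mathsf mf')=J(\mathsf mf)$.

This holds for every choice of the factor at one further split place $v_2$. Take that factor $\zeta$-regular, with $O(\zeta,\cdot)=1_U$ for a small neighbourhood $U$ of $c$. Cut it off to shrinking neighbourhoods of $a$. Dominated convergence gives $I_a(\mathsf mf')=J_a(\mathsf mf)$. Shrinking $U$ in (3) then isolates $c$. Finally, cancel the nonzero factors outside $S$. ∎

**Theorem 10.** For every good matching pair and every cuspidal $\pi$, we have $I_\pi(f')=J_\pi(f)$.

*Proof.* Apply a multiplier (M) that avoids $v_0$. The new pair is good, and it matches by Proposition 9. In (4), with $\nu=\nu_\pi$, only $\pi$ remains. Apply Proposition 8. ∎

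## 6. Proof of Theorem B

Choose a large finite set $S$ and a split place $v_0\notin S$. Let $\mathbf e$ be the idempotent of an Iwahori subgroup $\mathrm{Iw}$ of $\mathrm{GL}_n(F_{v_0})$. We use
$$f_{v_0}=\mathbf e\otimes\mathbf e\otimes1_{\mathcal O_E^n}.$$

*This factor may be treated as good.* Let $d=\mathrm{diag}(\varpi^{n-1},\dots,1)$. The Hecke operator of $\mathrm{Iw}\,d\,\mathrm{Iw}$ is invertible. So some polynomial in it with zero constant term acts as $\mathbf e$ on the first factor of $\pi_{v_0}$. That polynomial is supported on $\bigcup_{k\geq1}\mathrm{Iw}\,d^k\,\mathrm{Iw}$.

Elements of these double cosets have eigenvalues of distinct valuations. This follows from $(\mathrm{Iw}\,d\,\mathrm{Iw})^m=\mathrm{Iw}\,d^m\,\mathrm{Iw}$ and the spectral radius formula on exterior powers. Lemma 6 now gives a good function with the same values under $I_\pi$ and $J_\pi$.

*Suppose $P_V\neq0$.* For $S$ large, it is nonzero on vectors unramified outside $S$. At $v\in S$ take $(\alpha_v*\alpha_v^*)\otimes\bar\phi_v\otimes\phi_v$, with $\alpha_v$ an approximate identity. Then $J_\pi$ is a nonzero sum of squares.

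Elements near $1$ have normal polynomial. Applying Lemma 5 one place at a time, we obtain a matching pair with $J_\pi(f)\ne0$. Theorem 10 gives $I_\pi\neq0$, so $L(\frac12)\neq0$.

*Suppose $L(\frac12)\neq0$.* Then $I_\pi$ is a nonzero multiple of a product of nonzero local functionals, formed from the normalized Rankin–Selberg integrals. At $v_0$, the value on $f_{v_0}$ is a sum of squared absolute values of such integrals. It includes the spherical term, so it is nonzero.

At a nonsplit $v\in S$, Lemma 1 shows that the support contains an element with cyclic norm. Its polynomial is normal, so Lemma 5 applies. We obtain a matching pair with $I_\pi(f')\neq0$. By Theorem 10, some $P_V$ is nonzero.

By A(1), at most one space at each place has nonzero Hom. The Hasse principle then gives the remaining assertions. ∎

## 7. A local character identity

We work at a place of a number field, with the measures defined by rational gauge forms and $\psi$. Call a family of local constants *principal* if almost all equal $1$ and their product is $1$. Write $\doteq$ for equality up to a principal constant.

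Let $N\subset G$ be the upper unipotent group, and put $\psi_N(u)=\psi_E(\sum u_{k,k+1})$. Let $\pi$ be tempered. Give its Whittaker model the inner product obtained by integration over the mirabolic subgroup modulo $N$. Consider the two $N$-invariant functionals
$$\lambda_1(\Phi)=\int\Phi^\dagger(e_1,y)\,dy=\Phi(je_1),\qquad\lambda_2(\Phi)=\int\Phi^\dagger(x,e_n^*)\,dx.$$
Define
$$I^i_\pi(\alpha\otimes\Phi)=\sum_W\int_{N\backslash G}(\pi(\alpha)W)(g)\,\overline{W(\bar g)}\,\lambda_i(R(g)\Phi)\,dg,$$
$$J^V_\pi(\alpha\otimes\Phi)=\int_H\mathrm{tr}(\pi(h)\pi(\alpha))\,(\Omega(h,1)\Phi)(0)\,dh .$$

In Cartan coordinates $|a_k|\le1$, the matrix coefficients of $\omega$ are bounded by a multiple of $\Upsilon(h)=\prod|a_k|_E^{1/2}$. Harish-Chandra's function $\Xi^G$ cancels the Cartan Jacobian of $H$ up to logarithms. Thus
$$\int_H\Xi^G(h)\Upsilon(h)\,dh<\infty.\tag{5}$$
By (5) and the standard bounds on tempered Whittaker functions [BP2, §2], these functionals are continuous on Harish-Chandra's Schwartz space. They are continuous in $\pi$ and absolutely integrable for Plancherel measure.

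**Proposition 11.** There are nonzero constants $C^i_V$, independent of $\pi$, such that for every matching pair
$$I^i_\pi(f')=\nu_\pi(-1)\sum_VC^i_V\,J^V_\pi(f).$$
For a global $V$, the family $C^1_{V_v}$ is principal.

*Proof.* Following the strategy of [BP2], we first integrate over $\pi$. Let $\Psi,\Psi'$ be the descents in the chart $(1+t,t^n)$, with $\beta=1$ near $t^n$. They match up to a principal sign.

*The unitary side.* The Plancherel formula and (1) with $b=0$ give
$$\int\nu_\pi(-1)J^V_\pi(f)\,d\pi=\kappa_V\chi(j)\int_V\Psi_V(0,v)\,dv\doteq\int_{\mathfrak s_V\times V}\hat\Psi_V.\tag{6}$$
The constant is principal because $\Omega(-1,1)$ is that constant times a Fourier transform, and both operators preserve $\Theta$.

*The linear side.* The Whittaker–Plancherel formula [BP2, §2.14] gives
$$\int I^i_\pi(f')\,d\pi\doteq\int_{N\backslash G}\int_N\lambda_i((gf')(u))\,\psi_N(u)\,du\,dg.$$
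Let $N_0=N\cap G_0$. Write $u=u_1^{-1}(1+X)\bar u_1$, with $(u_1,X)\in N\times^{N_0}\mathfrak n_0$. This is an isomorphism with constant Jacobian, and $\psi_N(u)=\psi(2\sum X_{k,k+1})$. For $i=1$ the integral becomes
$$\int_{N_0\backslash G_0}\eta(\det h)\int_{\mathfrak n_0}\int_{F_n}\Psi'(h^{-1}Xh,h^{-1}e_1,yh)\,\psi(2\textstyle\sum X_{k,k+1})\,dy\,dX\,dh.$$

Fourier inversion replaces the $X$-integral by an integral of $\hat\Psi'$ over $Y\in Y_-+\mathfrak b_0$. Here $\mathfrak b_0$ is the upper triangular algebra and $Y_-$ has fixed nonzero rational subdiagonal entries. The map
$$(h,Y,y)\mapsto(h^{-1}Yh,h^{-1}e_1,yh)$$
identifies the domain of integration with the open set where $x$ is cyclic for $Y$. Its Jacobian is constant. Therefore
$$\int I^1_\pi(f')\,d\pi\doteq\int\hat\Psi'(Y,x,y)\,\eta(\det(x,Yx,\dots,Y^{n-1}x))\,dY\,dx\,dy.\tag{7}$$
The same computation, with absolute values outside the $X$-integral, justifies these changes of order.

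In (6) and (7), Lebesgue measure is, up to a principal constant, Haar measure on the orbits times Lebesgue measure on the $2n$ invariants. Indeed, over $\bar F$ the cyclic locus is $\mathrm{GL}_n$ times affine $2n$-space. The ratio of the gauge forms is an invariant unit, hence a constant in the number field. So (FT) gives the integrated identity, with $C^1_V$ principal.

For $i=2$, exchange $x$ and $y$. The factor in (7) becomes $\eta(\det(y,yY,\dots,yY^{n-1}))$. The product of the two factors is $\eta(\det(yY^{k+l}x))$, which depends only on $V$. So the integrated identity holds for $i=2$ as well.

*Removing the integral.* At a nonsplit place, Proposition 9 lets us insert any multiplier $\mathsf m(\pi)$. Use the Bernstein centre in the $p$-adic case, and the rapidly decreasing multipliers of (M) for $\mathrm{GL}_n(\mathbb C)$. These separate tempered representations, and the adjoint of a multiplier is a multiplier. Stone–Weierstrass and continuity give the identity for every $\pi$.

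At a split place, the integrated identity holds for all $\alpha$, and hence on Harish-Chandra's Schwartz space. There all smooth compactly supported functions of $\pi$ are multipliers, and they commute with transposition. The same conclusion follows. ∎

## 8. Proofs of A(2) and C

Any local datum can be globalized after changing $\psi$ by a square, which does not affect the statements. So Proposition 11 is available.

Let $\pi$ be tempered. The functional $I^1_\pi$ is nonzero. By Lemmas 1 and 5 it is nonzero on a member of a matching pair. Hence $J^V_\pi\neq0$ for some $V$. By A(1), exactly one space $V(\pi)$ has nonzero Hom, and $\mathcal I\neq0$ for that space.

**Lemma 12.** Let $\pi=\tau_1|\cdot|^{s_1}\times\dots\times\tau_r|\cdot|^{s_r}$, with $\tau_i$ tempered and $s_1\ge\dots\ge s_r$. Then $\mathrm{Hom}_H(\pi,\omega_V)\ne0$ for $V=\bigoplus V(\tau_i)$.

*Proof.* Let $P=MU$ be the inducing parabolic. Fix $e\in\bigotimes\tau_i$ and $\phi_0\in\omega_V$. For a section $\varphi$, put
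$$\ell(\varphi,\phi)=\int_H\langle\varphi(h),e\rangle\,\overline{\langle\omega(h)\phi,\phi_0\rangle}\,dh.$$

The top exterior vector of each $V(\tau_1)\oplus\dots\oplus V(\tau_k)$ has nonzero Hermitian length. So its $H$-translates have norm bounded below. In the Iwasawa decomposition of $h$, the partial determinants of the Levi component $m(h)$ are therefore bounded above. By the ordering of the $s_i$,
$$|\langle\varphi(h),e\rangle|\ll\Xi_P(h):=\delta_P^{1/2}(m(h))\,\Xi^M(m(h)).$$

Since $PH$ is open, $\int_{H_0}\Xi_P(kh)\,dk\ll\Xi^G(h)$ for a compact neighbourhood $H_0$ of $1$ in $H$. So (5) shows that $\ell$ converges.

The pairing $\ell$ is invariant. For sections concentrated near the identity coset, it approximates the product of the matrix coefficient integrals for the $\tau_i$. So it is nonzero for suitable $e$ and $\phi_0$. ∎

### Proof of A(2)

For $\pi$ as in Lemma 12, the off-diagonal blocks in the epsilon factor occur in pairs $M,{}^\sigma M^\vee$. Each pair contributes $\det M(-1)$. Collecting signs gives $e(\pi)=\prod e(\tau_i)$.

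Every generic representation has this form, so it suffices to treat tempered ones. Lemma 12 and (R1) settle principal series. This finishes the case $F=\mathbb R$, and also determines the signature.

Let $F$ be $p$-adic. The functional $\lambda_2$ evaluates the Fourier transform at an $F$-multiple of $e_n^*$. The local functional equation therefore gives
$$I^1_\pi=C\,\nu_\pi(-1)^n\,\epsilon(\tfrac12,\pi\times{}^\sigma\pi^\vee\times\mu^{-1},\psi_E)\,I^2_\pi,$$
with $C$ independent of $\pi$. Here $\nu_\pi(-1)^{n-1}$ comes from [JPSS], and one further sign comes from replacing $je_1$ by $e_1$. The two $L$-factors cancel by Galois conjugation.

Comparing with Proposition 11, $e(\pi)$ depends only on $V(\pi)$. Both spaces arise from unitary principal series, for which $e(\pi)=\mu(\det V(\pi))$. So this formula holds for every tempered $\pi$. ∎

### Proof of Theorem C

Put $\Delta_G=\prod_{k=1}^n\zeta_E(k)$ and $\Delta_H=\prod_{k=1}^nL(k,\eta^k)$. At almost all places, the standard compact subgroups have gauge volumes $\Delta_{G,v}^{-1}$ and $\Delta_{H,v}^{-1}$. The spherical Whittaker function has squared norm $L(1,\pi_v\times\pi_v^\vee)/\Delta_{G,v}$.

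By Lemma 4, $\Delta_{G,v}f'^0$ matches $\Delta_{H,v}^2f^0$. Proposition 11 then reads
$$\frac{L_v(\frac12)}{L(1,\pi_v\times\pi_v^\vee)}=\frac{\Delta_{H,v}}{\Delta_{G,v}}\,\mathcal I_v.$$
So $\mathcal I_v=\mathcal L_v$ for almost all $v$.

If some local Hom vanishes, both sides of the theorem are zero. Otherwise every $\mathcal I_v$ is a nonzero form. Take $S$ large. Multiplicity one holds by A(1), and by [S, SZ] at split places. So on vectors unramified outside $S$,
$$|P_V|^2=c\prod_{v\in S}\mathcal I_v .$$
We must show that $c$ is the partial product $\mathcal L^S$.

In Theorem 10 use gauge measures in $S$ and volume-one measures outside $S$. The measure on $H(\mathbb A)$ is then $\Delta_H^S\,dh$. Give $\pi$ the product over $S$ of the Whittaker inner products. By the Rankin–Selberg formula for the Petersson norm [LM, §4], this is $b$ times the Petersson product, where
$$b=\frac{\prod_{k=0}^{n-1}\zeta^S_E(s+k)}{L^S(s,\pi\times\pi^\vee)}\bigg|_{s=1}.$$
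Unfolding on one side, and the definition of $c$ on the other, give
$$I_\pi(f')=L^S(\tfrac12)\prod_{v\in S}I^1_{\pi_v}(f'_v),\qquad J_\pi(f)=\frac{c\,\Delta_H^S}{b}\prod_{v\in S}J^{V_v}_{\pi_v}(f_v).$$

As in §6, and now with $v_0\in S$, choose a good matching pair for which every $I^1_{\pi_v}(f'_v)$ is nonzero. By Proposition 11 the two products are equal, since the constants $C^1_{V_v}$ and $\nu_{\pi_v}(-1)$ are principal. Theorem 10 gives $c=b\,L^S(\frac12)/\Delta_H^S=\mathcal L^S$. ∎
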